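\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Graphs of large average degree with no dense $C_6$-free subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomassen conjectured in 1983 that sufficiently large average degree forces a subgraph with large average degree and large girth. K\"uhn and Osthus proved this for girth 6. We show that it fails for every larger girth, by constructing graphs of arbitrarily large average degree whose $C_6$-free subgraphs all have average degree less than 246. More generally, we determine the graphs $F$ for which large average degree forces an $F$-free subgraph of large average degree: they are exactly the graphs containing an odd cycle or a $4$-cycle. For every other $F$ we also give examples with arbitrarily large fractional chromatic number. This disproves a common weakening of the conjectures of Thomassen and of Erd\H{o}s and Hajnal, as well as the fractional version of the latter.
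\end{abstract}

\section{Introduction}
There are graphs whose average degree and girth are both arbitrarily large. In 1983, Thomassen~\cite{Th} conjectured that such graphs can be found inside every graph of large enough average degree. That is, for all $t$ and $g$, sufficiently large average degree should force a subgraph with average degree at least $t$ and no cycle shorter than $g$.

In a regular graph one finds such a subgraph by sampling edges at random and then destroying the few short cycles which survive. The general problem does not reduce to this case, because Pyber, R\"odl and Szemer\'edi~\cite{PRS} constructed graphs of arbitrarily large average degree with no $3$-regular subgraph. Still, any counterexample has to be extremely irregular. Following work of Dellamonica and R\"odl~\cite{DR}, O.~Janzer and Sudakov~\cite{JS} showed that the conjecture holds for graphs whose average degree is at least a large constant times $\log\log\Delta$, where $\Delta$ is the maximum degree.

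In an arbitrary graph, odd cycles are removed by passing to a largest cut. K\"uhn and Osthus~\cite{KO} showed that $4$-cycles can be removed too, which proves the conjecture for $g\le 6$. Other proofs were found by Dellamonica, Koubek, Martin and R\"odl~\cite{DKMR} and by Montgomery, Pokrovskiy and Sudakov~\cite{MPS}. The latter authors showed that average degree $2^{O(t^2\log t)}$ suffices, and asked about the next case, in which $6$-cycles are to be removed. We show that this cannot be done.

\begin{theorem}\label{thm:six}
For every $r$, there is a bipartite graph with average degree at least $r$ in which every subgraph with minimum degree at least $124$ contains a $6$-cycle.
\end{theorem}

Every $C_6$-free subgraph of such a graph has average degree less than $246$. Thus Thomassen's conjecture holds for girth $g$ if and only if $g\le 6$.

One might still hope to remove some longer even cycle, or at least some large and complicated bipartite graph. Following Christoph, B.~Janzer, Petrova and Steiner~\cite{CJPS}, call a graph $F$ \emph{avoidable} if, for every $t$, each graph of sufficiently large average degree has an $F$-free subgraph of average degree at least $t$. (They use minimum degree, which is equivalent.) Thomassen's conjecture says that every graph containing a cycle is avoidable. Our main result is that the two known reasons for a graph to be avoidable are the only ones.

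\begin{theorem}\label{thm:main}
For every $C_4$-free bipartite graph $F$ there is some $t$ such that, for every $r$, there is a bipartite graph with average degree at least $r$ in which every subgraph with minimum degree at least $t$ contains $F$. Consequently, a graph is avoidable if and only if it contains an odd cycle or a $4$-cycle.
\end{theorem}

Erd\H{o}s and Hajnal (see~\cite{Er}) posed the analogous problem for the chromatic number. It was recently answered in the negative by Kohlmeyer and Kruer, whose construction is explained and sharpened by Nguyen and Walczak~\cite{NW}: there are graphs of arbitrarily large chromatic number whose $C_4$-free subgraphs are $3$-colourable. This does not settle the common weakening of the two conjectures, that large chromatic number forces a subgraph of large girth and large \emph{average degree} (see Mohar and Wu~\cite[Conjecture 6]{MW}). Nor does it settle the version of the Erd\H{o}s--Hajnal problem for the fractional chromatic number, whose triangle-free case was proved in~\cite{MW}. Taking $F=C_6$ in our last theorem disproves both statements for every girth $g\ge7$.

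\begin{theorem}\label{thm:chi}
For every $C_4$-free bipartite graph $F$ there is a constant $c$ for which there are graphs of arbitrarily large fractional chromatic number whose $F$-free subgraphs all have average degree at most $c$.
\end{theorem}

Apart from standard concentration inequalities, our constructions use one external result, the multidimensional Szemer\'edi theorem in random sets (Theorem~\ref{thm:schacht}).

\vspace{0.25cm}
\noindent{\bf Notation.}\, We write $[r]=\{1,\dots,r\}$. A graph is $F$-free if it has no subgraph isomorphic to $F$. For a partition $\cP$ and a set $S$, the number of classes of $\cP$ which meet $S$ is $|S/\cP|$. The density of $S$ in a non-empty set $C$ is $|S\cap C|/|C|$. Logarithms are natural.

\section{The construction}\label{sec:con}
Fix a $C_4$-free bipartite graph $F$. Let one of its vertex classes be $[m]$, and let the other consist of $k$ vertices with neighbourhoods $E_1,\dots,E_k\subset[m]$. By enlarging $F$, we may assume that $m\ge3$, $k\ge2$ and $|E_i|\ge2$ for each $i$. Set
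\[
t=4km^2+5k+1.
\]

Given partitions $\cP_1,\dots,\cP_r$ of a set $A$ of \emph{points}, their \emph{incidence graph} has vertex classes $A$ and the disjoint union of $\cP_1,\dots,\cP_r$, with each point joined to the $r$ classes containing it. The classes of $\cP_j$, and the edges at them, have \emph{colour} $j$. For $K=\{j_1<\dots<j_k\}\subset[r]$, a \emph{$K$-copy} is a copy of $F$ formed by distinct points $a_1,\dots,a_m$ and classes $C_i\in\cP_{j_i}$ such that $a_s\in C_i$ whenever $s\in E_i$. Any set containing $a_1,\dots,a_m$ \emph{spans} this copy. All our results follow from the next theorem.

\begin{theorem}\label{thm:key}
For each $r\ge k$, there are partitions $\cP_1,\dots,\cP_r$ of a non-empty finite set $A$, and positive integers $D_0=1,D_1,\dots,D_r$, such that the following hold.
\begin{enumerate}[label=(\arabic*)]
\item Each class of $\cP_j$ has size at most $D_j/(8^rD_{j-1}^2)$.
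\item If $K\subset[r]$ is a $k$-set with least element $j$, then each $S\subset A$ with $|S|\ge |A|/(4^rD_{j-1})$ spans a $K$-copy.
\item Each subgraph of the incidence graph with minimum degree at least $t$ contains a $K$-copy for some $K$.
\end{enumerate}
\end{theorem}

As in the construction of Pyber, R\"odl and Szemer\'edi~\cite{PRS}, the classes of $\cP_j$ will grow very quickly with $j$. We want any subgraph of large minimum degree to fill, somewhere, a proportion of the points which depends only on its small colours. We plant so many copies of $F$ that such a proportion always spans one in the large colours. The difficulty is that a class of $\cP_j$ must take part in $K$-copies for every $K$ containing $j$, and yet stay small. To achieve this, we generate the classes by moves on a product space, in such a way that moves of one colour essentially commute, as they do in a lamplighter group. Moves of different colours will be very far from commuting.

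In this section we define the moves, and certain sets generated by them, called lines. In Section~\ref{sec:lines} we show that a set which is covered by few lines in three different ways must be dense somewhere. In Section~\ref{sec:main} we choose the partitions at random within the classes generated by the moves, which forces every subgraph of large minimum degree to yield such a set.

The source of non-commutativity is the following standard type of random construction.

\begin{lemma}\label{lem:free}
Let $W$ and $W'$ be finite abelian groups of orders $a$ and $b$, and let $Z$ be a cyclic group whose order is a sufficiently large multiple of $ab$. Then there are free actions of $W$ and $W'$ on the set $Z$ with the following property. If $h\in Z$, and $U\subset Z$ is a non-empty set such that $U$ meets at most $|U|/4$ orbits of $W$ and $U+h$ meets at most $|U|/4$ orbits of $W'$, then $|U|\ge|Z|/(2ab)^2$.
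\end{lemma}
\begin{proof}
Let $N=|Z|$. Take any two free actions, and conjugate the second by a uniformly random permutation of $Z$. Fix $h$ and $s$ with $4\le s\le N/(2ab)^2$. There are at most $(4eN/s)^{s/2}$ ways to choose $\lfloor s/4\rfloor$ orbits of each action, and at most $(ea/4)^s$ ways to choose an $s$-set $U$ inside the chosen orbits of $W$. The set $U+h$ lies inside the chosen orbits of $W'$ with probability at most $(bs/4N)^s$. Hence the property fails with probability at most $N\sum_s(ab\sqrt{s/N})^s$. The terms of the sum with $s\le N^{1/4}$ add up to $O(N^{-3/2})$, and each other term is at most $2^{-s}$. The failure probability therefore tends to $0$.
\end{proof}

\medskip\noindent{\bf Parameters.}
List the $k$-subsets of $[r]$ as $K_1,\dots,K_L$, so that $\min K_u$ is non-decreasing in $u$. We call $u\in[L]$ a \emph{stage}. Each stage $u$ has a set $\Lambda_u$ of \emph{types}, where $\Lambda_1,\dots,\Lambda_L$ are consecutive intervals of integers starting from $1$. Each type $\lambda$ has an integer $M_\lambda$, and we set
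\[
W_\lambda=\big(\Z/M_\lambda^{km}\Z\big)^m,\qquad q_\lambda=\prod_{\mu\le\lambda}|W_\mu|,\qquad b_u=\prod_{v<u}\prod_{\mu\in\Lambda_v}|W_\mu|.
\]
In particular, $q_0=b_1=1$. There are $r^5$ types in $\Lambda_1$. For $u\ge2$, the set $\Lambda_u$ consists of $(rb_u)^5$ \emph{children} for each type in $\Lambda_{u-1}$. The types thus form a forest, in which we speak of ancestors and descendants.

The numbers $M_\lambda$ are chosen in order, each sufficiently large in terms of $F$, $r$ and the earlier ones. We write $O_u(\cdot)$ and $\Omega_u(\cdot)$ when the implied positive constant depends only on $F$, $r$ and an upper bound for $b_u$. For example, $|\Lambda_u|=O_u(1)$. Hence we can assume that
\[
\eta_u:=\sum_{\lambda\in\Lambda_u}M_\lambda^{-1/4}
\]
is smaller than any given quantity of the form $\Omega_u(1)$. Last of all, let $n$ be a sufficiently large multiple of $b_{L+1}$.

If $\lambda\in\Lambda_u$ and $j$ is the $i$th smallest element of $K_u$, let $W_{\lambda,j}$ be the subgroup of vectors in $W_\lambda$ which are supported on $E_i$ and whose entries sum to zero. As $F$ is $C_4$-free, any two of the sets $E_i$ share at most one element. Therefore
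\begin{equation}\label{eq:linear}
W_{\lambda,j}\cap W_{\lambda,j'}=\{0\}\qquad\text{for distinct }j,j'\in K_u.
\end{equation}

\medskip\noindent{\bf Points.}
Stage $u$ has a coordinate $x_\lambda\in W_\lambda$ for each $\lambda\in\Lambda_u$, and a coordinate $z_{\lambda\mu}\in Z_u$ for each unordered pair of distinct types $\lambda,\mu\in\Lambda_u$. The one or two types in the subscript of a coordinate are its \emph{indices}. Let $X_u$ be the product of the groups of all these coordinates, and let $X=X_1\times\dots\times X_L$. We write $X_{<u}$, $X_{\ge u}$ and so on for the partial products, and $a_{<u}$, $a_{\ge u}$ for the projections of a point $a$. The group $Z_u$ is cyclic of order $n|X_{>u}|$, which defines $Z_L,\dots,Z_1$ in turn. Note that $|X|$ is polynomial in $n$ when the other parameters are fixed.

For each coordinate $z_{\lambda\mu}$ of stage $u$, fix actions of $W_\lambda$ and $W_\mu$ on $Z_u$ as in Lemma~\ref{lem:free}. A \emph{row} of $X_{<u}$ is a subset obtained by letting one $z$-coordinate vary and fixing all the other coordinates.

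\medskip\noindent{\bf Moves.}
We define the moves one stage at a time. Each move is reversible, and has a stage, a type and a colour. A move of stage $v$ does not change the coordinates of earlier stages and, for every $u$, its effect on $a_{<u}$ depends only on $a_{<u}$. Thus moves can also be applied to points of $X_{<u}$.

Suppose the moves of all stages before $u$ have been defined. For $p,p'\in X_{<u}$, write $p\sim_jp'$ if a sequence of moves of colour $j$ takes $p$ to $p'$. This equivalence relation is preserved by projection to $X_{<v}$ for $v\le u$. Its classes have size at most $b_u$, by Lemma~\ref{lem:classes}(a) below applied to the earlier stages. We measure \emph{distance} in the graph on $X_{<u}$ in which $p$ and $p'$ are adjacent if $p\sim_jp'$ for some $j$. A ball of radius $5$ has at most $(rb_u)^5$ points. We can therefore greedily give each $p\in X_{<u}$ a type $\tau(p)\in\Lambda_u$ so that
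\begin{itemize}
\item distinct points at distance at most $5$ have different types, and
\item if $u\ge2$, then $\tau(p)$ is a child of $\tau(p_{<u-1})$.
\end{itemize}
For $p\in X_{<u}$, let
\[
N(p)=\{p'\in X_{<u}:p'\sim_jp\text{ for some }j\in K_u\}\qquad\text{and}\qquad T(p)=\tau(N(p)).
\]
A coordinate of a stage after $u$ is \emph{frozen} at $p$ if one of its indices has an ancestor in $T(p)$. Let $Y_p$ be the subgroup of $X_{>u}$ in which the coordinates frozen at $p$ are zero.

Next, choose functions $\phi_p:W_{\tau(p)}\to Y_p$, for $p\in X_{<u}$, with all values independent and uniformly random. Say that $p$ \emph{produces} $h$ if $h=\phi_p(x')-\phi_p(x)$ for some $x\ne x'$. We fix a choice such that, for each row $R$ of $X_{<u}$, each group $Y$ of the form $Y_p$ and each $h\in Y$,
\begin{equation}\label{eq:spread}
\Big|\Big\{p\in\bigcup_{o\in R}N(o):\ Y_p=Y\text{ and $p$ produces }h\Big\}\Big|\le 2kb_{u+1}^3\frac{|R|}{|Y|}.
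\end{equation}
This is possible because the left side is a sum of at most $kb_u|R|$ independent indicator variables, each with mean at most $b_{u+1}^2/|Y|$. As $|R|\ge n|Y|$, Chernoff's bound shows that \eqref{eq:spread} fails with probability at most $e^{-n/3}$, while the number of triples $(R,Y,h)$ is polynomial in $n$.

Now let $p\in X_{<u}$ and $\lambda=\tau(p)$. For $g\in W_\lambda$, let $\alpha_p(g)$ be the permutation of $X_{\ge u}$ which simultaneously
\begin{itemize}
\item replaces $x_\lambda$ by $x_\lambda+g$,
\item applies $g$ to $z_{\lambda\mu}$, using the action fixed above, for each $\mu\in\Lambda_u\setminus T(p)$, and
\item adds $\phi_p(x_\lambda+g)-\phi_p(x_\lambda)$ to the component in $X_{>u}$.
\end{itemize}
This defines a free action $\alpha_p$ of $W_\lambda$. For $j\in K_u$, a \emph{move} of stage $u$, type $\lambda$ and colour $j$ takes a point $(p,y)\in X_{<u}\times X_{\ge u}$ with $\tau(p)=\lambda$ to $(p,\alpha_p(g)y)$, for some $g\in W_{\lambda,j}$. This completes the definition.

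\medskip
Let $\cQ_j^\lambda$ be the partition of $X$ generated by the moves of colour $j$ and type at most $\lambda$, so that $\cQ_j^0$ consists of singletons. A \emph{line} of stage $u$ and colour $j\in K_u$ is a set
\[
\{(o,\alpha_p(g)y):g\in W_{\tau(p),j}\},\qquad\text{where }o,p\in X_{<u},\ o\sim_jp\text{ and }y\in X_{\ge u}.
\]
Each line comes with a specified such $p$, called its \emph{source}. The restrictions in the definition of $\alpha_p$ are there to make the following lemma true.

\begin{lemma}\label{lem:classes}
Let $\lambda\in\Lambda_u$ and $j\in[r]$.
\begin{enumerate}[label=(\alph*)]
\item Each class of $\cQ_j^\lambda$ has size at most $q_\lambda$.
\item If a class of $\cQ_j^\lambda$ has more than $q_{\lambda-1}$ points, then $j\in K_u$ and the class is covered by at most $q_{\lambda-1}$ lines of stage $u$ and colour $j$.
\item If $j\in K_u$ and $\tau(a_{<u})=\lambda$, then $x_\lambda$ is constant on the class of $\cQ_j^{\lambda-1}$ containing $a$.
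\item Any two points on a line of stage $u$ and colour $j$ are joined by moves of colour $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $u$. Let $a\in X$, and let $C$ be the set of points reached from $a$ by moves of colour $j$ and stage less than $u$. Then $|C|\le b_u$. If $j\notin K_u$, then $C$ is the class of $a$ in $\cQ_j^\lambda$ and there is nothing more to prove. So let $j\in K_u$, and let $B$ be the $\sim_j$-class of $a_{<u}$. The points of $B$ have distinct types. For $p\in B$, let $\alpha_p$ act on $B\times X_{\ge u}$ through the second factor.

If $p,p'\in B$ are distinct, then $\tau(p')\in T(p)$ and $\tau(p)\in T(p')$, so neither $\alpha_p$ nor $\alpha_{p'}$ changes $z_{\tau(p)\tau(p')}$. The two actions therefore involve disjoint sets of coordinates of stage $u$. As they only translate the later coordinates, they commute.

Consider next a move of colour $j$ and stage $v<u$, made over a point $o\in B$. It has the form $(o,y)\mapsto(o',y+h)$, where $o'\in B$ and $h\in X_{\ge u}$ do not depend on $y$. For each $p\in B$ we have $p_{<v}\sim_jo_{<v}$ and $j\in K_v$, so $p_{<v}\in N(o_{<v})$. Hence every coordinate with index $\tau(p)$ is frozen at $o_{<v}$, and $h$ vanishes on it. It follows that $\alpha_p(g)(y+h)=\alpha_p(g)y+h$, so $\alpha_p$ commutes with this move as well.

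Let $\Gamma$ be the group generated by the groups $\alpha_p(W_{\tau(p),j})$ with $p\in B$ and $\tau(p)\le\lambda$, and define $\Gamma'$ likewise with $\tau(p)<\lambda$. By what we have shown, the classes of $a$ in $\cQ_j^\lambda$ and $\cQ_j^{\lambda-1}$ are contained in $\Gamma C$ and $\Gamma'C$ respectively, and these sets have sizes at most $q_\lambda$ and $q_{\lambda-1}$. This gives (a). If no point of $B$ has type $\lambda$, then $\Gamma=\Gamma'$. If $p\in B$ has type $\lambda$, then $\Gamma C$ is the union of the lines of colour $j$ with source $p$ through the points of $\Gamma'C$, and $x_\lambda$ is constant on $\Gamma'C$. This gives (b) and (c). For (d), we get from $(o,y)$ to $(o,\alpha_p(g)y)$ by travelling from $o$ to $p$ with earlier moves of colour $j$, making one move of stage $u$, and retracing our steps.
\end{proof}

\section{Sets covered by few lines}\label{sec:lines}
The following lemma is the main step in the proof. Note that the density in its conclusion does not depend on the parameters of any stage after $w$.

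\begin{lemma}\label{lem:three}
Let $u<v<w$ be stages. Let $j_u\in K_u$, $j_v\in K_v$ and $j_w\in K_w$ be colours, each of which lies in only one of the sets $K_u,K_v,K_w$. Let $S\subset X$ be non-empty, and suppose that, for each $s\in\{u,v,w\}$, $S$ is covered by at most $\eta_s|S|$ lines of stage $s$ and colour $j_s$. Then, for some $o\in X_{\le w}$, $S$ has density $\Omega_{w+1}(1)$ in $\{o\}\times X_{>w}$.
\end{lemma}

Each stage has its own role. Stage $u$ provides tuples of points whose later lines have sources which are close together, but lie outside each other's sets $N(p)$. At stage $v$, two such sources act on a common $z$-coordinate, and Lemma~\ref{lem:free} makes $S$ dense in that direction. This gives an enormous number of sources at stage $w$, and the translations they produce fill a large part of $X_{>w}$.

\begin{proof}
For each $s\in\{u,v,w\}$, assign each point of $S$ to one line of stage $s$ in the given cover which contains it.

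\medskip\noindent\emph{Step 1: forming tuples.}
Call $a,a'\in X$ \emph{linked} if
\[
a_{\le u}\sim_jp\sim_{j'}p'\sim_ja'_{\le u}
\]
for some $p,p'\in X_{\le u}$, $j\in\{j_v,j_w\}$ and $j'\ne j_u$. We claim that, on a line of stage $u$ and colour $j_u$, each point $a$ is linked to at most $2rb_u^3$ points.

To see this, let $\lambda$ be the type of the source, and fix $j$ and $j'$. Let $V=W_{\lambda,j'}$ if $j'\in K_u$, and $V=\{0\}$ otherwise. Consider the natural map to $X_{<u}\times(W_\lambda/V)$. There are no moves of stage $u$ and colour $j$, and those of stage $u$ and colour $j'$ do not change the image of a point. The effect of an earlier move on the image depends only on the image, and the earlier moves of any one colour lead from a given image to at most $b_u$ images. So there are at most $b_u^3$ possibilities for the image of $a'$. By \eqref{eq:linear} the map is injective on the line, and the claim follows.

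From the points assigned to each line of stage $u$, greedily take disjoint tuples $(a^0,\dots,a^{2k})$ of pairwise unlinked points, until only $O_u(1)$ points remain. As $\eta_u$ is small, in total we get a family $\cT$ of at least $|S|/(4k+2)$ disjoint tuples.

Take a tuple in $\cT$ and $s\in\{v,w\}$. Let $p_s^i\in X_{<s}$ be the source of the line of stage $s$ to which $a^i$ is assigned. For $i\ne i'$,
\begin{equation}\label{eq:sources}
p_s^i\text{ and }p_s^{i'}\text{ have distance at most }3,\qquad\text{but}\qquad p_s^{i'}\notin N(p_s^i).
\end{equation}
Indeed, $p_s^i\sim_{j_s}a^i_{<s}\sim_{j_u}a^{i'}_{<s}\sim_{j_s}p_s^{i'}$ by Lemma~\ref{lem:classes}(d). If $p_s^i\sim_{j'}p_s^{i'}$ for some $j'\in K_s$, then $j'\ne j_u$, and projecting to $X_{\le u}$ would show that $a^i$ and $a^{i'}$ are linked.

Two tuples are \emph{translates} if one is obtained by adding the same element of $X$ to every point of the other. For $s\in\{v,w\}$, they are \emph{$(s,i)$-equivalent} if they are translates and their points $a^i$ are assigned to the same line of stage $s$. This line determines $a^i_{\le u}$. Given $a^i_{\le u}$, the differences $a^{i'}-a^i$ are determined by the source of the line of stage $u$ and by $2k$ group elements, for which there are $O_{u+1}(1)$ choices. Hence
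\begin{equation}\label{eq:few}
\text{the number of $(s,i)$-classes in $\cT$ is }O_v(\eta_s|S|).
\end{equation}

\noindent\emph{Step 2: filling one coordinate.}
As $|\Lambda_v|=O_v(1)$, there are types $\lambda,\mu\in\Lambda_v$ such that $\Omega_v(|S|)$ tuples have $\tau(p_v^0)=\lambda$ and $\tau(p_v^1)=\mu$. Keep only these. Then repeatedly delete any $(v,0)$-class or $(v,1)$-class with at most three remaining tuples. By \eqref{eq:few}, as $\eta_v$ is small, we are left with a family $\cT'$ of $\Omega_v(|S|)$ tuples.

Let $\mathcal C$ be a connected component of $\cT'$ under $(v,0)$- and $(v,1)$-equivalence. Its tuples are translates of each other by elements of $X_{\ge v}$. As a $\sim_{j_v}$-class has at most one point of each type, they all have the same sources $p=p_v^0$ and $p'=p_v^1$. By \eqref{eq:sources}, each point of $N(p)$ is different from $p'$ and within distance $4$ of it, so $\mu\notin T(p)$. Similarly, $\lambda\notin T(p')$. Thus $\lambda\ne\mu$, and both $\alpha_p$ and $\alpha_{p'}$ act freely on the coordinate $z=z_{\lambda\mu}$.

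Let $U$ be the set of values of $z(a^0)$ over the tuples in $\mathcal C$, and let $h$ be the common value of $z(a^1-a^0)$. Each $W_\lambda$-orbit which meets $U$ does so in at least four elements, and the same holds for $W_\mu$-orbits and $U+h$. By Lemma~\ref{lem:free},
\[
|\mathcal C|\ge|U|=\Omega_{v+1}(|Z_v|).
\]

Partition $\cT'$ into \emph{bundles}, putting two tuples in the same bundle if they are translates by an element supported on the coordinate $z$. As we move through $\mathcal C$, the point $a^0$ is acted on by $\alpha_p$ and by the conjugate of $\alpha_{p'}$ by a fixed translation. Once $z$ is ignored, these two actions involve disjoint sets of coordinates of stage $v$, and hence commute. Therefore $\mathcal C$ meets at most $|W_\lambda||W_\mu|\le b_{v+1}$ bundles. Summing over the components, there are $O_{v+1}(|S|/|Z_v|)$ bundles.

\medskip\noindent\emph{Step 3: filling the later coordinates.}
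As $|\Lambda_w|=O_w(1)$, we can keep $\Omega_w(|S|)$ tuples of $\cT'$ which agree, for every $i$, on $\tau(p_w^i)$ and $T(p_w^i)$, and hence on the group $Y_i:=Y_{p_w^i}$. We claim that
\begin{equation}\label{eq:sum}
Y_0+\dots+Y_{2k}=X_{>w}.
\end{equation}
Fix one of these tuples and a type $\nu\in\Lambda_w$. By \eqref{eq:sources}, any two points of $\bigcup_iN(p_w^i)$ have distance at most $5$, so at most one of them has type $\nu$. Again by \eqref{eq:sources}, this point is $\sim_j$-equivalent to at most one $p_w^i$ for each $j\in K_w$. So $\nu\in T(p_w^i)$ for at most $k$ values of $i$. A coordinate has at most two indices, so each coordinate of $X_{>w}$ is frozen at no more than $2k$ of the $2k+1$ sources. This proves \eqref{eq:sum}.

Now repeatedly delete any bundle with fewer than $\rho|Z_v|$ remaining tuples and, for any $i$, any $(w,i)$-class with only one remaining tuple. By Step 2 and \eqref{eq:few}, as $\eta_w$ is small, we can choose $\rho=\Omega_w(1)$ so that some tuples survive. From now on we consider only these.

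For a bundle $B$, let $y(B)$ be the common value of $a^0_{>w}$ on it. An \emph{$i$-step} goes from $B$ to $B'$ if a tuple of $B$ is $(w,i)$-equivalent to a different tuple, which lies in $B'$. In this case, $y(B')-y(B)$ is an element of $Y_i$ produced by the source $p_w^i$ of these tuples. Every tuple of $B$ gives at least one $i$-step. The points $a^i_{<w}$ of the tuples in $B$ are distinct and lie in one row of $X_{<w}$, so these tuples have at least $\rho|Z_v|/b_w$ different sources $p_w^i$. By \eqref{eq:spread}, the $i$-steps from $B$ therefore reach at least $\sigma|Y_i|$ different values of $y$, where $\sigma=\rho/(2kb_{w+1}^4)$.

Let $Y'_i=Y_0+\dots+Y_i$. Starting from any bundle $B$, make an $i$-step, then an $(i-1)$-step, and so on down to a $0$-step. By induction on $i$, we can reach in this way at least $\sigma^{i+1}|Y'_i|$ values of $y$, all of which lie in $y(B)+Y'_i$. Indeed, for $i\ge1$ the first step reaches at least
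\[
\frac{\sigma|Y_i|}{|Y_i\cap Y'_{i-1}|}=\frac{\sigma|Y'_i|}{|Y'_{i-1}|}
\]
cosets of $Y'_{i-1}$, and the induction hypothesis applies in each of them.

Fix a starting bundle and take $i=2k$. By \eqref{eq:sum}, the bundles reached contain at least $\rho\sigma^{2k+1}|Z_v||X_{>w}|$ tuples, and the points $a^0\in S$ of these tuples are distinct. These points agree in all coordinates of stages before $w$ except $z$. Moreover, since $\tau(p_w^i)$ and $T(p_w^i)$ are fixed, the coordinates of stage $w$ after each step are determined by their values before it and one group element. The points thus have at most $b_{w+1}^{2k+1}|Z_v|$ different projections to $X_{\le w}$. The most popular projection $o$ satisfies the lemma.
\end{proof}

\section{Proof of the main result}\label{sec:main}
We now choose the partitions. For each colour $j$, let $\cP_j^0$ be the partition of $X$ into singletons. For each type $\lambda$ in turn, give every class of every $\cP_j^{\lambda-1}$ an independent and uniformly random \emph{label} in $[M_\lambda]$. Form $\cP_j^\lambda$ by merging those classes of $\cP_j^{\lambda-1}$ which lie in the same class of $\cQ_j^\lambda$ and have the same label. Thus $\cP_j^\lambda$ refines $\cQ_j^\lambda$. Let $\cP_j$ be the final partition.

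We need two properties, each of which holds after deleting a few points. First, dense sets span copies of $F$. Second, a set cannot contain many merges unless it has many points in common with classes of the partitions $\cQ_j^\lambda$.

For the first, we use the following case of a theorem of Schacht~\cite[Theorem 2.3]{Sch} (see also Conlon and Gowers~\cite{CG}). A \emph{corner} in $\Z^m$ is a set $\{x+ce_1,\dots,x+ce_m\}$, where $c$ is a positive integer and $e_1,\dots,e_m$ is the standard basis. For $F=C_6$, the way we use corners is the familiar link between corners and triangles in linear triple systems (see~\cite{RS,So}).

\begin{theorem}\label{thm:schacht}
For all $m\ge3$ and $0<\eps<1$ there is some $C_0$ such that the following holds. Let $R$ contain each point of $[N]^m$ independently with probability $p\ge C_0N^{-1/(m-1)}$. Then, with probability tending to $1$ as $N\to\infty$, each subset of $R$ of size at least $\eps|R|$ contains a corner.
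\end{theorem}

We apply this with $N=M^{km}$ and $p=M^{-k}=N^{-1/m}$. It gives a function $\eps(M)$, tending to $0$ as $M\to\infty$, such that the conclusion holds for $\eps=\eps(M)$ with probability at least $1-\eps(M)$.

For $p\in X_{<u}$, a \emph{block} of stage $u$ and type $\tau(p)$ is the product of $\{p\}$ with an orbit of $\alpha_p$. The blocks of any one stage partition $X$.

\begin{lemma}\label{lem:copies}
For each $\lambda\in\Lambda_u$ there is a random set $B_\lambda\subset X$, with $\E|B_\lambda|\le2^{-\lambda-2}|X|$, such that each $S\subset X\setminus B_\lambda$ with density at least $\eps(M_\lambda)$ in some block of type $\lambda$ spans a $K_u$-copy.
\end{lemma}
\begin{proof}
Condition on the partitions $\cP_j^{\lambda-1}$, and write $M=M_\lambda$ and $\eps=\eps(M)$. The coordinate $x_\lambda$ identifies each block of type $\lambda$ with $W_\lambda$, and hence with $[M^{km}]^m$. By Lemma~\ref{lem:classes}(c), for each $j\in K_u$ the points of the block lie in different classes of $\cP_j^{\lambda-1}$. The labels of these classes therefore give the points of the block independent and uniformly random vectors in $[M]^{K_u}$. Split the block into $M^k$ \emph{cells} according to these vectors. Each cell contains each point of the block independently with probability $M^{-k}$.

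Call a cell $R$ \emph{bad} if it has a subset of size at least $\eps|R|$ with no corner, and let $B_\lambda$ be the union of the bad cells. By the Cauchy--Schwarz inequality, a cell $R$ contributes at most $(\eps\,\E|R|^2)^{1/2}\le\sqrt{2\eps}\,\E|R|$ to $\E|B_\lambda|$. Hence $\E|B_\lambda|\le\sqrt{2\eps}\,|X|\le2^{-\lambda-2}|X|$.

A set $S$ as in the statement has density at least $\eps$ in some non-empty cell. This cell is not bad, so $S$ contains a corner $a_s=x+ce_s$, $s\in[m]$, inside it. Let $j$ be the $i$th smallest element of $K_u$. For $s,s'\in E_i$ we have $c(e_s-e_{s'})\in W_{\lambda,j}$, so $a_s$ and $a_{s'}$ differ by a move of type $\lambda$ and colour $j$. As they have the same labels, they lie in the same class of $\cP_j^\lambda$, and hence of $\cP_j$. This gives a $K_u$-copy.
\end{proof}

For the second property, let $S\subset X$. Call a class $C$ of $\cQ_j^\lambda$ \emph{light} for $S$ if $|C\cap S|\le M_\lambda^{1/2}$, and \emph{heavy} otherwise. The merges within light classes are counted by
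\[
f_\lambda(S)=\sum_{j\in[r]}\ \sum_{\text{light }C\in\cQ_j^\lambda}\Big(\big|(C\cap S)/\cP_j^{\lambda-1}\big|-\big|(C\cap S)/\cP_j^\lambda\big|\Big).
\]
Let $c_\lambda(S)$ be the number of components of the graph on $S$ in which two points are adjacent if they share a class of $\cQ_j^\lambda$ for some $j$. The next bound telescopes when summed over $\lambda$, which is why $t$ does not depend on $r$.

\begin{lemma}\label{lem:merges}
For each type $\lambda$ there is a random set $B'_\lambda\subset X$, with $\E|B'_\lambda|\le2^{-\lambda-2}|X|$, such that each $S\subset X\setminus B'_\lambda$ satisfies
\[
f_\lambda(S)\le2^{-\lambda}|S|+2km^2\big(c_{\lambda-1}(S)-c_\lambda(S)\big).
\]
\end{lemma}
\begin{proof}
Both sides are additive over the components counted by $c_\lambda(S)$. So we can let $B'_\lambda$ be the union of all sets $U$ with $c_\lambda(U)=1$ which violate the inequality. Condition on the partitions $\cP_j^{\lambda-1}$, and fix $a\in X$.

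Suppose that $a\in U$, $|U|=s$, $c_\lambda(U)=1$ and $c_{\lambda-1}(U)=c$. Then $U$ has a spanning tree in which $s-c$ edges lie within classes of the partitions $\cQ_j^{\lambda-1}$, and the other $c-1$ edges lie within classes of the partitions $\cQ_j^\lambda$. There are at most $8^s$ rooted trees on $s$ vertices with a marked set of edges. By Lemma~\ref{lem:classes}(a), the number of such sets $U$ is thus at most
\[
8^s(rq_{\lambda-1})^{s-c}(rq_\lambda)^{c-1}\le(8rq_{\lambda-1})^sM_\lambda^{km^2(c-1)}.
\]
Given $U$, reveal one at a time the labels of the classes of the partitions $\cP_j^{\lambda-1}$ which meet $U$ and lie in classes that are light for $U$. There are at most $rs$ of these labels, and $f_\lambda(U)$ counts those which repeat an earlier label from the same light class. Each is such a repeat with conditional probability at most $M_\lambda^{-1/2}$. Hence $f_\lambda(U)\ge x$ with probability at most $2^{rs}M_\lambda^{-x/2}$. Taking $x=2^{-\lambda}s+2km^2(c-1)$ and summing over $c\le s$, the probability that $a\in B'_\lambda$ is at most
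\[
\sum_{s\ge1}s\Big(2^{r+3}rq_{\lambda-1}M_\lambda^{-2^{-\lambda-1}}\Big)^s\le2^{-\lambda-2}.\qedhere
\]
\end{proof}

Together with Lemma~\ref{lem:three}, these two lemmas give Theorem~\ref{thm:key}.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Fix labels for which $A=X\setminus\bigcup_\lambda(B_\lambda\cup B'_\lambda)$ has size at least $|X|/2$, and restrict the partitions $\cP_j$ to $A$.

Let $\Delta_j$ be the product of $|W_\lambda|$ over the types of all stages $u$ with $\min K_u\le j$. No later stage has moves of colour $j$, so the classes of $\cP_j$ have size at most $\Delta_j$ by Lemma~\ref{lem:classes}(a). Thus (1) holds with $D_j=8^r\Delta_jD_{j-1}^2$. If $\min K_u=j$, then $D_{j-1}=O_u(1)$. A set as in (2), with $K=K_u$, therefore has density $\Omega_u(1)$ in $X$, and so in some block of stage $u$. By Lemma~\ref{lem:copies}, it spans a $K_u$-copy.

For (3), let $H$ be a subgraph with minimum degree at least $t$, and let $S=V(H)\cap A$. Consider an edge of $H$ of colour $j$ at a point $a$. There is a least type $\lambda$ such that the class of $a$ in $\cP_j^\lambda$ contains another point of $S$. Call $\lambda$ the type of the edge, and call the edge \emph{light} or \emph{heavy} according as the class of $a$ in $\cQ_j^\lambda$ is light or heavy for $S$.

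Suppose that a class of $\cP_j^\lambda$ contains exactly $\ell$ classes of $\cP_j^{\lambda-1}$ which meet $S$. Its points lie in no edges of colour $j$ and type $\lambda$ if $\ell\le1$, and in at most $\ell\le2(\ell-1)$ such edges otherwise. By Lemma~\ref{lem:merges}, the number of light edges is thus at most
\[
2\sum_\lambda f_\lambda(S)\le(4km^2+2)|S|.
\]
Hence at least $|S|/(4km^2+3)$ points of $S$ lie in at most $4km^2+2$ light edges, and therefore in at least $5k-1$ heavy edges.

Let $a$ be such a point. For a heavy edge of colour $j$ at $a$, let $u(j)$ be the stage of its type $\lambda$. As $M_\lambda^{1/2}\ge q_{\lambda-1}$, Lemma~\ref{lem:classes}(b) gives $j\in K_{u(j)}$. Let $K$ consist of the $k$ largest colours of heavy edges at $a$. On the remaining colours of heavy edges at $a$, form a graph by joining each $j$ to those which lie in $K_{u(j)}\setminus\{j\}$. This graph is $(2k-2)$-degenerate, hence $(2k-1)$-colourable, and it has at least $4k-1$ vertices. So it has an independent set of size three. These three colours have distinct stages $u<v<w$, and, calling them $j_u,j_v,j_w$, each lies in only one of $K_u,K_v,K_w$. Furthermore, $\min K>j_w\ge\min K_w$, so $K=K_{w'}$ for some $w'>w$.

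By the pigeonhole principle, there is a set $S'\subset S$ of $\Omega_1(|S|)$ points which all give the same $K$, the same stages $u,v,w$ and the same colours $j_u,j_v,j_w$. Each partition $\cQ_j^\lambda$ has at most $|S|M_\lambda^{-1/2}$ heavy classes. By Lemma~\ref{lem:classes}(b), for each $s\in\{u,v,w\}$ the set $S'$ is therefore covered by at most
\[
\sum_{\lambda\in\Lambda_s}q_{\lambda-1}M_\lambda^{-1/2}|S|\le\eta_s|S'|
\]
lines of stage $s$ and colour $j_s$. By Lemma~\ref{lem:three}, $S'$ has density $\Omega_{w+1}(1)$ in some set $\{o\}\times X_{>w}$. As $w'>w$, this set is partitioned by blocks of stage $w'$, and $S'$ has density $\Omega_{w'}(1)$ in one of them. By Lemma~\ref{lem:copies}, $S'$ spans a $K$-copy. At each point of $S'$, the edges of all the colours in $K$ belong to $H$, so this copy lies in $H$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:six} and~\ref{thm:main}]
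We may assume that $r\ge k$. Take the incidence graph from Theorem~\ref{thm:key}. As $|E_i|\ge2$ for each $i$, a set with one point from each class of $\cP_j$ spans no $K$-copy with $j\in K$. By (2), $\cP_j$ therefore has fewer than $|A|/4^r$ classes. So the graph has $r|A|$ edges and at most $2|A|$ vertices, and its average degree is at least $r$. By (3), each subgraph with minimum degree at least $t$ contains $F$. For $F=C_6$ we have $k=m=3$ and $t=124$.

Every graph with average degree at least $2t$ has a subgraph with minimum degree at least $t$, so no $C_4$-free bipartite graph is avoidable. All other graphs are avoidable, since large average degree forces a bipartite $C_4$-free subgraph of large average degree~\cite{KO}.
\end{proof}

\section{Fractional chromatic number}
In this section we deduce Theorem~\ref{thm:chi} from Theorem~\ref{thm:key}. We adapt a random graph of B.~Janzer, Steiner and Sudakov~\cite{JSS}, which has layers of rapidly decreasing size, with each vertex choosing a random neighbour in each later layer. In our version, these choices are made by whole classes of the partitions $\cP_j$.

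Let $r$ be large, take $A$, $\cP_j$ and $D_j$ from Theorem~\ref{thm:key}, and let $N$ be a large multiple of $|A|D_1\cdots D_r$. Note that $D_j\ge8^rD_{j-1}^2$ by (1). Let $V_1,\dots,V_r$ be disjoint sets with $|V_i|=N/D_i$, each partitioned into copies of $A$. For each $i<j$, and each class $C$ of $\cP_j$ in each copy of $A$ in $V_i$, independently choose a uniformly random vertex of $V_j$, the \emph{head} of $C$, and join it to every point of $C$. Let $G$ be the resulting graph, which has at most $N$ vertices. We direct the edges towards the heads, and give colour $j$ to those directed into $V_j$. Each vertex has at most one out-edge of each colour.

We first bound the weight of the independent sets of $G$.

\begin{lemma}\label{lem:frac}
With probability tending to $1$ as $N\to\infty$, $G$ has fractional chromatic number at least $r/(\log r+3)$.
\end{lemma}
\begin{proof}
For $I\subset V(G)$, let $\gamma_j$ be the density of $I$ in $V_j$. For $i<j$, let $\beta_{i,j}$ be the proportion of vertices in $V_i$ with no neighbour in $I\cap(V_j\cup\dots\cup V_r)$, so that $\beta_{i,r+1}=1$.

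Fix $i<j\le r$ and $I\cap(V_j\cup\dots\cup V_r)$, for which there are at most $2^{r|V_j|}$ choices, and condition on the edges of colours greater than $j$. Then $\beta_{i,j}|V_i|$ is a sum of independent variables, one with values in $[0,|C|]$ for each class $C$ of colour $j$ in $V_i$, and $\beta_{i,j}$ has mean $(1-\gamma_j)\beta_{i,j+1}$. By (1), each such class has $|C|\le8^{-r}|V_i|/|V_j|$. By Hoeffding's inequality,
\[
\beta_{i,j}\le(1-\gamma_j)\beta_{i,j+1}+r^{-2}
\]
fails with probability at most $\exp(-2r^{-4}8^r|V_j|)\le\exp(-2r|V_j|)$. So, with probability tending to $1$, it holds for all $i$, $j$ and $I$.

Suppose it does, and let $I$ be independent. Then $\gamma_i\le\beta_{i,i+1}\le\exp(-\sum_{j>i}\gamma_j)+1/r$ for each $i$. Thus $\gamma_i\le2/r$ whenever $\sum_{j>i}\gamma_j\ge\log r$, while the remaining $\gamma_i$ add up to at most $\log r+1$. If each vertex of $V_i$ has weight $1/|V_i|$, then the total weight is $r$, and each independent set has weight at most $\log r+3$.
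\end{proof}

Next, we show that a small set of vertices involves few classes of small colours.

\begin{lemma}\label{lem:heads}
With probability at least $1/2$, the following holds for each $2\le J\le r$ and each non-empty $S\subset V(G)$ with $|S|\le N/D_J$. Fewer than $2|S|$ classes of colours less than $J$ both meet $S$ and have their head in $S$.
\end{lemma}
\begin{proof}
A set $S$ of size $s$ meets at most $rs$ classes, and one with colour less than $J$ has its head in $S$ with probability at most $sD_{J-1}/N$. For given $J$ and $s$, the probability of failure is therefore at most
\[
\binom Ns2^{rs}\Big(\frac{sD_{J-1}}N\Big)^{2s}\le\Big(\frac{e2^rD_{J-1}^2s}{N}\Big)^s\le(e4^{-r})^s.
\]
The sum of this over $J$ and $s$ is less than $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
Fix $G$ satisfying the conclusions of Lemmas~\ref{lem:frac} and~\ref{lem:heads}. Let $H$ be an $F$-free subgraph with vertex set $S$, and let $s=|S|\ge1$. Take the largest $J\in\{0,\dots,r\}$ with $s\le N/D_J$. At most $2s$ edges of $H$ have colour $J$ or $J+1$.

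Replace each edge of $H$ of colour less than $J$ by the corresponding edge between a point and a class. By Lemma~\ref{lem:heads}, we get a graph with at most $3s$ vertices, which is a disjoint union of subgraphs of copies of the incidence graph. A $K$-copy in it would give a copy of $F$ in $H$, because its $k$ classes have their heads in different layers, all later than the layer of its points. By (3), it has no subgraph with minimum degree at least $t$, so it has at most $3ts$ edges.

Finally, suppose that $J+2\le r$, so that $s>N/D_{J+1}$. Let $K$ be a $k$-set of colours with $\min K\ge J+2$. By (2), applied in each copy of $A$, at most $N/(4^rD_{J+1})<s/4^r$ vertices have out-edges in $H$ of all the colours in $K$. So at most $s/2^r$ vertices have $k$ or more out-edges in $H$ of colours at least $J+2$. The number of edges of $H$ with these colours is thus at most $(k-1)s+rs/2^r\le ks$.

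Altogether, $H$ has average degree at most $2(3t+k+2)$, which does not depend on $r$.
\end{proof}

\section{Concluding remarks}
\begin{itemize}
\item Theorem~\ref{thm:main} shows that the theorem of K\"uhn and Osthus is the strongest of its kind. Let $\mathcal G$ be any class of graphs closed under taking subgraphs. Then large average degree forces a subgraph in $\mathcal G$ of large average degree if and only if $\mathcal G$ contains every $C_4$-free bipartite graph. By their theorem, the graphs in Theorems~\ref{thm:six} and~\ref{thm:main} can also be taken to be $C_4$-free.
\item We have not optimised the constant $124$, and our graphs are enormous compared with their average degree. By~\cite{JS}, an $n$-vertex graph whose $C_6$-free subgraphs have bounded average degree has $O(n\log\log n)$ edges. Can this order be attained?
\item Our results do not decide the other question raised in~\cite{MPS}, whether average degree polynomial in $t$ forces a $C_4$-free subgraph of average degree $t$. Nor do they decide whether large fractional chromatic number forces a $C_4$-free subgraph of large fractional chromatic number. If $F$ contains a $4$-cycle, then \eqref{eq:linear} fails, and with it the first step in the proof of Lemma~\ref{lem:three}.
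\end{itemize}

\end{document}
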